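\documentclass[11pt]{article}
\usepackage{a4wide,times,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}[1][]{\noindent{\bf Proof#1.} }{\hfill$\square$\medskip}

\newcommand\ev{\operatorname{ev}}
\newcommand\Hilb{\operatorname{Hilb}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\reg{\operatorname{reg}}
\newcommand\supp{\operatorname{supp}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}

\begin{document}

\begin{center}
{\bf \Large Linear resolutions in polynomial time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
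A monomial ideal with $r$ generators of degree $d$ determines $r$ explicit points in affine $d$-space. We show that the ideal has a linear resolution exactly when the Hilbert function of these points satisfies one numerical equation. It follows that linear resolutions can be recognized in deterministic polynomial time, in every characteristic and with no bound on the degree. So can componentwise linear monomial ideals and, dually, Cohen-Macaulay and sequentially Cohen-Macaulay complexes of any dimension given by their facets.
\end{abstract}

\section{Introduction}

We give a numerical criterion for a monomial ideal to have a linear resolution, and we use it to decide this property in polynomial time. Recall that an ideal $I\subset k[x_1,\ldots,x_n]$ generated in degree $d$ has a linear resolution if $\beta_{i,j}(I)=0$ whenever $j\neq i+d$. Suppose $I$ is generated by $r$ squarefree monomials of degree $d$. Choose any distinct scalars $a_1,\ldots,a_n$ and substitute $z-a_v$ for $x_v$. The generators become monic polynomials of degree $d$ in $z$, which we regard as $r$ points of $k^d$. If $H$ is the Hilbert function of these points, then
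$$\sum_{j\geq 0}\bigl(r-H(j)\bigr)\ \geq\ \beta_{1,d+1}(I),$$
and equality holds if and only if $I$ has a linear resolution (Theorem~\ref{criterion}). The right side is an elementary count. The left side is found by linear algebra on vectors of length $r$.

In degree two, Fr\"oberg identified the squarefree ideals with linear resolutions as the edge ideals of complements of chordal graphs (\cite{Froberg}), and these are quickly recognized. In higher degree the answer depends on the characteristic, and the known criteria are homological. Eagon and Reiner showed that $I$ has a linear resolution exactly when its Alexander dual complex is Cohen-Macaulay (\cite{ER}), which Reisner's theorem expresses through the homology of all links (\cite{Reisner}). Phan, building on~\cite{GPW}, characterized the lcm-lattices of ideals with linear resolutions by the Cohen-Macaulay property together with a condition on degrees (\cite{Phan}; see also~\cite{Yuzvinsky} and~\cite{DM}). These criteria inspect objects of exponential size: already for $(x_1,\ldots,x_n)$ the lcm-lattice has $2^n$ elements. The regularity test of Bayer and Stillman (\cite{BS}) works in the space of all forms of degree $d$, which is exponentially large when $n$ and $d$ grow together.

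We know of no earlier polynomial-time test that covers all degrees, and the neighboring problems are hard. Deciding shellability, the dual of having linear quotients, is NP-complete (\cite{GPPTW}), and so is deciding partitionability (\cite{Woodroofe}). For a complex given by its facets, computing homology is NP-hard (\cite{AS}) and computing the Euler characteristic is \#P-hard (\cite{RS}). Our test never computes the homology of a link.

In Section~\ref{interpolation section} we prove a Cohen-Macaulay criterion for quotients of squarefree monomial ideals. The principle behind it is classical. Castelnuovo bounded the genus of a curve by the Hilbert function of a hyperplane section, with equality for arithmetically Cohen-Macaulay curves (see~\cite{Harris}, and~\cite{HU} for sections of varieties of higher dimension). Our proof ends as the proof of Saito's freeness criterion does (\cite{Saito}). We also use the linear parameters of Kind and Kleinschmidt (\cite{KK}) and the algorithm of M\"oller and Buchberger (\cite{MB}); a test for posets by matrices indexed by maximal chains is due to Garsia (\cite{Garsia}). What matters here is that one explicit set of points, with one point for each facet, decides the question.

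In Section~\ref{linear section} we deduce the criterion above and the polynomial-time test, which also returns the Betti numbers. In Section~\ref{characteristic section} we treat all fields at once, by computing an integer that vanishes in $k$ exactly when the resolution over $k$ is not linear.

In Section~\ref{componentwise section} we pass to componentwise linear ideals. This needs a second idea, because the modules to be tested have generators that are not part of the input. We find them by counting first syzygies whose multidegrees contain a prescribed set. As a result we also obtain the irreducible decomposition of a componentwise linear ideal in polynomial time. Finally, in Section~\ref{complexes section} we apply these results to simplicial complexes, homology spheres and polytopes.

\section{Interpolation on Squarefree Quotients}\label{interpolation section}

Let $S=k[x_1,\ldots,x_n]$, and write $x_G=\prod_{v\in G}x_v$ for $G\subset[n]$. The homological properties studied below depend only on the characteristic of $k$, so we may extend $k$ freely. Fix distinct elements $a_1,\ldots,a_n\in k$.

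In algorithmic statements the characteristic is part of the input, written in binary, and all algorithms are deterministic. In characteristic zero we take $k=\QQ$ and $a_v=v$. In characteristic $p\geq n$ we take $k=\FF_p$ and $a_v=v$. If $p<n$, exhaustive search finds an extension of $\FF_p$ with between $n$ and $n^2$ elements. We use without comment that ranks and solutions of linear systems over these fields can be found in polynomial time (\cite{Schrijver}, Chapter 3).

\begin{definition}\rm
A {\em squarefree quotient} is a module $M=J/K$, where $K\subsetneq J$ are squarefree monomial ideals; we allow $J=S$ and $K=0$. A set $G\subset[n]$ is a {\em face} of $M$ if $x_G\in J-K$. The maximal faces are the {\em facets} and the minimal faces are the {\em generators}. Say $M$ is {\em pure of dimension $e$} if every facet has $e$ elements. In that case the faces with $e-1$ elements are the {\em ridges}.
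\end{definition}

The case $J=S$ is a Stanley-Reisner ring, whose only generator is $\emptyset$. In general a set is a face exactly when it contains a generator and lies in a facet. The monomials whose supports are faces form a basis of $M$, so
\begin{equation}\label{face series}
\Hilb(M,t)=\sum_{G}\Bigl(\frac{t}{1-t}\Bigr)^{|G|},
\end{equation}
where $G$ runs over the faces.

For the rest of this section $M$ is pure of dimension $e\geq1$. Let $\cF$ be its set of facets, let $r=|\cF|$, and put
$$\rho(M):=er-\#\{\text{ridges of }M\}.$$
Expanding Equation~\ref{face series} at $t=1$ gives
\begin{equation}\label{expansion}
\Hilb(M,t)=r(1-t)^{-e}-\rho(M)(1-t)^{1-e}+O\bigl((1-t)^{2-e}\bigr).
\end{equation}

Define linear forms $\theta_i:=\sum_v a_v^{\,i-1}x_v$ for $1\leq i\leq e$, and let $R:=k[\theta_1,\ldots,\theta_e]$. For each facet $F$ define a point $p_F\in k^n$ with support $F$ by
$$p_F(v):=\prod_{w\in F-\{v\}}(a_v-a_w)^{-1}\qquad(v\in F).$$
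By Lagrange interpolation, if $g(z)$ has degree less than $e$, then $\sum_{v\in F}g(a_v)p_F(v)$ is the coefficient of $z^{e-1}$ in $g$. Hence at every $p_F$ we have $\theta_1=\cdots=\theta_{e-1}=0$ and $\theta_e=1$.

The ideal $K$ vanishes at every $p_F$, so there is an evaluation map
$$\ev:M\to k^{\cF},\qquad f\mapsto\bigl(f(p_F)\bigr)_{F\in\cF}.$$
Let $V_j(M)$ be the image of the degree $j$ part of $M$. Multiplication by $\theta_e$ shows $V_{j-1}(M)\subset V_j(M)$. Moreover $V_e(M)=k^{\cF}$, because $\ev(x_F)$ is nonzero in position $F$ and nowhere else. Put
$$h_j(M):=\dim V_j(M)-\dim V_{j-1}(M).$$

\begin{theorem}\label{module theorem}
Let $M$ be a pure squarefree quotient of dimension $e\geq 1$. Then
$$\sum_j j\,h_j(M)\geq\rho(M),$$
with equality if and only if $M$ is Cohen-Macaulay. If equality holds, then
\begin{itemize}
\item[(i)] $M$ is a free $R$-module and $\Hilb(M,t)=(1-t)^{-e}\sum_j h_j(M)t^j$;
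\item[(ii)] $\ev$ induces isomorphisms $(M\otimes_Rk)_j\cong V_j(M)/V_{j-1}(M)$, where $k=R/(\theta_1,\ldots,\theta_e)$.
\end{itemize}
\end{theorem}

\begin{proof}
For each facet $F$ the Vandermonde matrix $(a_v^{\,i-1})_{i\leq e,\,v\in F}$ is invertible, so $R$ maps isomorphically onto $S_F:=S/(x_v:v\notin F)$. Each basis monomial of $M$ survives in some $S_F$, so $M$ embeds in $\bigoplus_F S_F\cong R^r$. Thus $M$ is a finitely generated torsion-free graded $R$-module. It has rank $r$ by Equation~\ref{expansion}, and it is Cohen-Macaulay if and only if it is free. Under the embedding, $\ev$ is reduction modulo the maximal ideal $(\theta_1,\ldots,\theta_{e-1},\theta_e-1)$.

Write $h_j=h_j(M)$. Choose homogeneous $b_1,\ldots,b_r\in M$, with $h_j$ of them in degree $j$, whose images form a basis of $k^{\cF}$. Their determinant is nonzero modulo that maximal ideal, so they are a basis of a free submodule $N\subset M$. The Hilbert series of $N$ is $(1-t)^{-e}\sum h_jt^j$. Subtracting it from Equation~\ref{expansion} gives
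$$\Hilb(M/N,t)=\Bigl(\sum_j jh_j-\rho(M)\Bigr)(1-t)^{1-e}+O\bigl((1-t)^{2-e}\bigr).$$
The coefficient in parentheses is the multiplicity of $M/N$ if this module has dimension $e-1$, and is zero otherwise. This proves the inequality.

Suppose equality holds. Then $(M/N)_{\mathfrak p}=0$ for every prime $\mathfrak p\subset R$ of height at most one. An element of $M$ is uniquely a combination of the $b_i$ with coefficients in the fraction field of $R$, and these coefficients lie in $R_{\mathfrak p}$ for all such $\mathfrak p$. Since $R$ is normal, they lie in $R$. Hence $M=N$ is free.

Conversely, suppose $M$ is free, with homogeneous basis $c_1,\ldots,c_r$. Then $V_j(M)$ is spanned by the vectors $\ev(c_i)$ with $\deg c_i\leq j$. The $r$ vectors $\ev(c_i)$ span $k^{\cF}$, so they are independent, and $h_j$ is the number of $c_i$ of degree $j$. This gives $(i)$, and comparison with Equation~\ref{expansion} gives $\sum jh_j=\rho(M)$. Finally, $\ev$ sends the degree $j$ part of $(\theta_1,\ldots,\theta_e)M$ into $V_{j-1}(M)$. So the map in $(ii)$ is well defined. It is a surjection between spaces of dimension $h_j$.
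\end{proof}

Although $M$ may have exponentially many faces, the spaces $V_j(M)$ are small and easy to find.

\begin{prop}\label{filtration prop}
Suppose we are given the facets of $M$ and a list of faces that includes its generators. In polynomial time we can find monomials $b_1,\ldots,b_r$ such that, for each $j$, the vectors $\ev(b_i)$ with $\deg b_i\leq j$ form a basis of $V_j(M)$. In particular, we can decide in polynomial time whether $M$ is Cohen-Macaulay.
\end{prop}

\begin{proof}
Proceed by increasing degree. Multiplication by $x_v$ acts on $k^{\cF}$ by the diagonal matrix with entries $p_F(v)$, and it sends $V_{j-2}(M)$ into $V_{j-1}(M)$. Therefore $V_j(M)$ is spanned by
\begin{itemize}
\item $V_{j-1}(M)$,
\item the vectors $\ev(x_vb_i)$ with $\deg b_i=j-1$, and
\item the vectors $\ev(x_G)$ for listed faces $G$ of size $j$.
\end{itemize}
Keep each new vector that is independent of those already kept, and stop after degree $e$. Apart from the listed faces, at most $nr$ monomials are examined in all. Every entry of every vector is zero or the reciprocal of a product of at most $e^2$ differences $a_v-a_w$, so over $\QQ$ it has polynomial length. The ridges are found among the $er$ sets $F-\{v\}$. Now apply Theorem~\ref{module theorem}.
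\end{proof}

\section{Linear Resolutions}\label{linear section}

Let $I\subset S$ be minimally generated by $r$ monomials of degree $d$. The number of its linear first syzygies is $\beta_{1,d+1}(I)=nr-\dim_k I_{d+1}$. Choose distinct scalars $a_{v,l}$, one for each power $x_v^l$ with $l\geq 1$ that divides a generator. To the generator $m=x_1^{b_1}\cdots x_n^{b_n}$ attach the monic polynomial
$$\pi_m(z):=\prod_{v=1}^n\prod_{l=1}^{b_v}(z-a_{v,l}).$$
Its $d$ lower coefficients are the coordinates of a point $P_m\in k^d$. Let $H(j)$ be the dimension of the space of functions on $\{P_m\}$ given by polynomials of degree at most $j$, with $H(-1)=0$.

\begin{theorem}\label{criterion}
For every choice of the distinct scalars,
$$\sum_{j\geq0}\bigl(r-H(j)\bigr)\geq\beta_{1,d+1}(I),$$
and equality holds if and only if $I$ has a linear resolution over $k$. In that case
$$\beta_i(I)=\sum_{j\geq 0}\binom{j}{i}\bigl(H(j)-H(j-1)\bigr).$$
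\end{theorem}

The Betti numbers will come from the following standard calculation, which is needed again in Section~\ref{componentwise section}.

\begin{lemma}\label{dual series lemma}
Let $M$ be a Cohen-Macaulay pure squarefree quotient of dimension $e\geq1$. Let $Q$ be a squarefree quotient whose faces are the complements of the faces of $M$. If $Q$ has a linear resolution, then $\beta_i(Q)=\sum_j\binom{j}{i}h_j(M)$.
\end{lemma}

\begin{proof}
Put $h(u)=\sum h_j(M)u^j$. Equation~\ref{face series} and Theorem~\ref{module theorem} give $h(u)=\sum_Gu^{|G|}(1-u)^{e-|G|}$, summed over the faces of $M$. Hence
$$(1-t)^n\Hilb(Q,t)=\sum_Gt^{n-|G|}(1-t)^{|G|}=t^{n-e}h(1-t).$$
Since $Q$ is generated in degree $n-e$, the left side is $t^{n-e}\sum_i\beta_i(Q)(-t)^i$.
\end{proof}

\begin{proof}[ of Theorem~\ref{criterion}]
The case $r=1$ is clear, so let $r\geq2$. Polarization preserves the graded Betti numbers (\cite{HHbook}, Section 1.6), and it does not change the points. So we may assume that $I$ is squarefree, that every variable divides a generator, and that $a_{v,1}=a_v$. Then $e:=n-d\geq1$.

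Let $\Delta$ be the complex whose facets are the sets $F_m:=[n]-\supp m$, and let $M=k[\Delta]$. By the theorem of Eagon and Reiner (\cite{ER}), $I$ has a linear resolution if and only if $M$ is Cohen-Macaulay.

The squarefree monomials of degree $d+1$ in $I$ correspond to the ridges of $\Delta$. The remaining monomials of degree $d+1$ in $I$ are the $dr$ distinct products $x_vm$ with $x_v\mid m$. Therefore
$$\beta_{1,d+1}(I)=nr-dr-\#\{\text{ridges}\}=\rho(M).$$

Next, for every $v\in[n]$ we have
$$p_{F_m}(v)=\pi_m(a_v)\prod_{w\in[n]-\{v\}}(a_v-a_w)^{-1},$$
and the product on the right does not depend on $m$. Since $n>d$, the functionals $\pi\mapsto\pi(a_v)$ span the dual of the space of polynomials of degree at most $d$. So $V_j(M)$ consists of the values of the forms of degree $j$ in the $d+1$ coefficients of $\pi_m$. The leading coefficient is $1$, and thus $\dim V_j(M)=H(j)$. It follows that
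$$\sum_jj\,h_j(M)=\sum_{j\geq0}\bigl(r-H(j)\bigr).$$
Now apply Theorem~\ref{module theorem}, and then Lemma~\ref{dual series lemma} with $Q=I$.
\end{proof}

\begin{example}\rm
The ideal $(x_1x_2,x_2x_3,x_3x_4)$ gives three noncollinear points in the plane. The sum in Theorem~\ref{criterion} is $2$, and there are two linear syzygies, so the resolution is linear. The edge ideal of a pentagon has five linear syzygies. Any five points in the plane have $H(0)=1$ and $H(1)\leq3$, so the sum is at least $6$ and the resolution is not linear.
\end{example}

\begin{example}\rm
Let $\Delta$ be the six-vertex triangulation of the real projective plane, which is Cohen-Macaulay exactly when $\operatorname{char}k\neq2$ (\cite{Reisner}). The dual ideal has $10$ cubic generators and $15$ linear syzygies. Ten points in $k^3$ give a sum of at least $9+6=15$, with equality exactly when $H(2)=10$. So for any six distinct scalars, the ten points lie on a quadric if and only if the characteristic is two.
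\end{example}

\begin{theorem}\label{linear algorithm}
Given the generators of a monomial ideal $I$, with exponents written in binary, one can decide in polynomial time whether $I$ has a linear resolution. If it does, its graded Betti numbers can be computed in polynomial time.
\end{theorem}

\begin{proof}
Discard redundant generators, and answer no unless those that remain have the same degree. Divide them by their greatest common divisor, which only shifts the resolution. Let $r$ be their number and $d$ their new degree. We may assume $r\geq2$.

Join two generators by an edge when their least common multiple has degree $d+1$. Suppose the first syzygies of $I$ are linear. Setting all variables equal to $1$ in a presentation of $I$ shows that this graph is connected. Along an edge each exponent changes by at most one, and each variable is absent from some generator. So all exponents are less than $r$.

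We may therefore answer no if some exponent is at least $r$. Otherwise the polarization of $I$ has fewer than $nr$ variables. Apply Proposition~\ref{filtration prop} to the ring $M$ in the proof of Theorem~\ref{criterion}.
\end{proof}

\begin{corollary}
Fix $t\geq0$. For monomial ideals $I$ generated in a single degree $d$, the condition $\reg I\leq d+t$ can be decided in polynomial time.
\end{corollary}

\begin{proof}
The condition holds exactly when $(x_1,\ldots,x_n)^tI$ has a linear resolution (\cite{EG}). This ideal has at most $n^tr$ generators.
\end{proof}

Phan attached to each finite atomic lattice $L$ a minimal squarefree ideal $M(L)$ with lcm-lattice $L$. It has one variable for each meet-irreducible element, and the generator belonging to an atom is the product of the variables of the meet-irreducibles not above that atom. He proved that if some monomial ideal with lcm-lattice $L$ has a linear resolution, then $M(L)$ has one (\cite{Phan}, Section 5). His characterization of these lattices can now be checked without listing their elements.

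\begin{corollary}
Given a monomial ideal $I$ with lcm-lattice $L$, one can decide in polynomial time whether some monomial ideal with lcm-lattice isomorphic to $L$ has a linear resolution.
\end{corollary}

\begin{proof}
Assume $r\geq2$, and identify each element of $L$ with the set of generators dividing it. For each positive exponent $l$ with which $x_v$ occurs in a generator, let $Z_{v,l}$ be the set of generators not divisible by $x_v^l$. There are at most $nr$ such sets, and $L$ consists of their intersections. The meet-irreducibles are those $Z_{v,l}$ that differ from the intersection of the sets properly containing them. So $M(L)$ can be written down in polynomial time, and Theorem~\ref{linear algorithm} applies to it.
\end{proof}

\section{Changing the Characteristic}\label{characteristic section}

Theorem~\ref{linear algorithm} treats one characteristic at a time. Since the points can be chosen with integer coordinates, all characteristics can be treated together.

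\begin{theorem}\label{characteristic theorem}
Given a monomial ideal $I$, with exponents written in binary, one can compute in polynomial time an integer $\tau\geq0$ with the following property: for every field $k$, the ideal $I$ has a linear resolution over $k$ if and only if $\tau\neq0$ in $k$.
\end{theorem}

\begin{proof}
Betti numbers in positive characteristic are at least those over $\QQ$. So if the resolution over $\QQ$ is not linear, we take $\tau=0$. Assume it is linear. As in Theorem~\ref{linear algorithm}, we may assume that $I$ is squarefree with $r\geq2$ generators of degree $d$ in $n$ variables.

Take $a_v=v$, so that the points $P_m$ lie in $\ZZ^d$. For $0\leq j<n$ let $\Lambda_j\subset\ZZ^r$ be generated by the value vectors of the monomials of degree at most $j$ in the $d$ coordinates. Let $\tau_j$ be the order of the torsion subgroup of $\ZZ^r/\Lambda_j$.

Let $p\geq n$ be prime. The $a_v$ remain distinct modulo $p$, so Theorem~\ref{criterion} applies over $\FF_p$. Over both $\QQ$ and $\FF_p$ we have $H(j)=r$ for $j\geq n-d$. For smaller $j$, the value of $H(j)$ over $\FF_p$ is at most its value over $\QQ$, with equality exactly when $p\nmid\tau_j$. The number $\beta_{1,d+1}(I)$ does not depend on the field. Hence the resolution over $\FF_p$ is linear if and only if $p$ divides no $\tau_j$.

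It remains to compute the $\tau_j$. The entries of all value vectors are bounded by $B=(n+1)^{dn}$, so every minor formed from them is bounded by $D=(rB)^r$. Suppose we have a list of monomials whose vectors generate $\Lambda_{j-1}$. Adding their multiples by the $d$ coordinates gives a list for $\Lambda_j$, which we shorten as follows.

First select a maximal linearly independent sublist. It generates a subgroup of index at most $D$ in $\Lambda_j$. Then go through the other vectors, and keep one only if it is not in the group generated so far. Each vector kept at least halves the index, so the new list has at most $r+\log_2D$ members. The membership tests and the number $\tau_j$ are obtained from Hermite and Smith normal forms in polynomial time (\cite{KB}).

Finally, remove from $\prod_j\tau_j$ all prime factors less than $n$. Test each prime less than $n$ by Theorem~\ref{linear algorithm}, and multiply by those for which the resolution is not linear. The result is $\tau$.
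\end{proof}

In particular, $I$ has a linear resolution over every field exactly when $\tau=1$. No factoring is needed to check this.

\section{Componentwise Linear Ideals}\label{componentwise section}

An ideal $I$ is componentwise linear if, for each $j$, the ideal generated by its elements of degree $j$ has a linear resolution (\cite{HH}). Write $I_{\leq j}$ for the ideal generated by the elements of degree at most $j$. By the truncation criterion of~\cite{EG}, $I$ is componentwise linear if and only if $\reg I_{\leq j}\leq j$ for all $j$. Testing each component directly is too slow, since a component can have exponentially many more generators than $I$.

\begin{theorem}\label{componentwise theorem}
Given the generators of a monomial ideal $I$, with exponents written in unary, one can decide in polynomial time whether $I$ is componentwise linear. If it is, its graded Betti numbers and its irredundant irreducible decomposition can be computed in polynomial time.
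\end{theorem}

The proof occupies the rest of the section. For an $\mathbb{N}^n$-graded $S$-module $M$ and a set $\sigma\subset[n]$, define the submodule
$$M^\sigma:=\bigoplus_{\supp b\,\supset\,\sigma}M_b.$$
The functor $M\mapsto M^\sigma$ is exact. It takes free modules to free modules, since it sends the principal ideal $(x^b)$ to $(x^b)\cap(x_\sigma)$.

\begin{lemma}\label{link lemma}
Let $M$ be a Cohen-Macaulay pure squarefree quotient of dimension $e$. If $M^\sigma\neq0$, then it is also a Cohen-Macaulay pure squarefree quotient of dimension $e$. Its facets are the facets of $M$ containing $\sigma$. Its generators are among the sets $G\cup\sigma$, where $G$ is a generator of $M$.
\end{lemma}

\begin{proof}
If $M=J/K$, then $M^\sigma=(J\cap(x_\sigma))/(K\cap(x_\sigma))$. Its faces are the faces of $M$ containing $\sigma$, which gives the statements about facets and generators. Applying the functor to a minimal free resolution of $M$ gives a free resolution of $M^\sigma$ of length at most $n-e$. So $M^\sigma$ has depth at least $e$.
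\end{proof}

The multigraded Betti numbers of a squarefree quotient lie in squarefree degrees, as one sees from the Taylor resolutions of $J$ and $K$. We identify these degrees with subsets of $[n]$.

\begin{prop}\label{syzygy prop}
Let $M$ be a Cohen-Macaulay pure squarefree quotient of dimension $e\geq1$ with $r$ facets. There are at most $nr$ sets $N$ with $\beta_{1,N}(M)\neq0$. Given the facets and generators of $M$, they can be listed in polynomial time.
\end{prop}

\begin{proof}
For $\sigma\subset[n]$ put
$$t_i(\sigma):=\sum_{N\supset\sigma}\beta_{i,N}(M).$$
We first show how to compute $t_1(\sigma)$. Let $\cK$ be the Koszul complex of $M$ on $x_1,\ldots,x_n$, with its multigrading. Up to shifts in degree,
$$\cK_i^\sigma=\bigoplus_{T\subset[n],\ |T|=i}M^{\sigma-T},$$
and the differential is made of the maps $\pm x_v:M^{\sigma-T}\to M^{\sigma-(T-\{v\})}$ for $v\in T$. By Lemma~\ref{link lemma} and Theorem~\ref{module theorem}, $\cK^\sigma$ is a bounded complex of free $R$-modules.

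Let $\mathbf F$ be the minimal multigraded free resolution of $M$, and let $\cK(S)$ be the Koszul complex of $S$. There are multigraded quasi-isomorphisms of complexes of $S$-modules
$$\cK\longleftarrow\mathbf F\otimes_S\cK(S)\longrightarrow\mathbf F\otimes_Sk,$$
and the complex on the right has zero differential. Apply the exact functor $(-)^\sigma$. We find that $\cK^\sigma$ is quasi-isomorphic over $R$ to the complex with zero differential whose $i$th term is $k^{t_i(\sigma)}$. Since $\Tor_1^R(k,k)$ has dimension $e$, it follows that
\begin{equation}\label{koszul equation}
\dim H_0(\cK^\sigma\otimes_Rk)=t_0(\sigma),\qquad
\dim H_1(\cK^\sigma\otimes_Rk)=t_1(\sigma)+e\,t_0(\sigma).
\end{equation}

These two homology groups involve only the terms with $|T|\leq2$. By Theorem~\ref{module theorem} $(ii)$, each $M^{\sigma-T}\otimes_Rk$ is the associated graded space of the filtration $V_j(M^{\sigma-T})$. We regard all these filtrations as lying in $k^{\cF}$, where $\cF$ is the set of facets of $M$. Proposition~\ref{filtration prop} and Lemma~\ref{link lemma} provide bases for them. Each map $x_v$ is induced by the diagonal matrix with entries $p_F(v)$, so its matrix in these bases is found by solving linear systems. Thus Equation~\ref{koszul equation} gives $t_1(\sigma)$ in polynomial time. It also gives $t_1(\emptyset)\leq\dim(\cK_1\otimes_Rk)=nr$.

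Now list the sets $N$ one at a time, together with the numbers $\beta_{1,N}(M)$. At each stage let
$$u(\sigma):=t_1(\sigma)-\sum_{\text{listed }N\supset\sigma}\beta_{1,N}(M).$$
This is the sum of $\beta_{1,N}(M)$ over the unlisted $N\supset\sigma$. If $u(\emptyset)=0$, the list is complete. Otherwise start from $\sigma=\emptyset$ and add one element at a time, keeping $u(\sigma)>0$, until no element can be added. The final $\sigma$ is unlisted and has $\beta_{1,\sigma}(M)=u(\sigma)>0$. Add it to the list. There are at most $nr$ stages, and each uses $O(n^2)$ values of $t_1$.
\end{proof}

Let $\Delta\neq\{\emptyset\}$ be a nonvoid simplicial complex on $[n]$. Let $J_e$ be the Stanley-Reisner ideal of the subcomplex generated by the facets with at least $e$ elements, with $J_e=S$ if there are none. Put $D_e:=J_{e+1}/J_e$. The faces of $D_e$ are the faces of $\Delta$ whose largest containing facet has exactly $e$ elements. So $D_e$ is zero or pure of dimension $e$, and its facets are the facets of $\Delta$ of size $e$. The complex $\Delta$ is sequentially Cohen-Macaulay if and only if every nonzero $D_e$ is Cohen-Macaulay (\cite{Stanley}, Section III.2).

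\begin{prop}\label{sequential prop}
Given the $r$ facets of $\Delta$, one can decide in polynomial time whether $\Delta$ is sequentially Cohen-Macaulay. If it is, then it has at most $nr+1$ minimal nonfaces. These, and the numbers $h_j(D_e)$, can be computed in polynomial time.
\end{prop}

\begin{proof}
We find the minimal generators of $J_e$ for $e=n,n-1,\ldots,1$, starting from $J_{n+1}=S$. Suppose those of $J_{e+1}$ are known. If $\Delta$ has no facet of size $e$, then $J_e=J_{e+1}$.

Otherwise, the generators of $D_e$ are the supports of those minimal generators of $J_{e+1}$ that lie in a facet of size $e$. So Proposition~\ref{filtration prop} decides whether $D_e$ is Cohen-Macaulay. If it is not, answer no. If it is, consider the exact sequence of multigraded vector spaces
$$\Tor_1^S(D_e,k)\longrightarrow J_e\otimes_Sk\longrightarrow J_{e+1}\otimes_Sk.$$
It shows that each minimal generator $x_N$ of $J_e$ is a minimal generator of $J_{e+1}$ or has $\beta_{1,N}(D_e)\neq0$. Proposition~\ref{syzygy prop} lists the sets of the second kind. Among all these candidates, keep the sets that are minimal with the property of lying in no facet of size at least $e$. These give the minimal generators of $J_e$.

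At this step the list grows by at most $n$ times the number of facets of size $e$. So it never has more than $nr+1$ members. The last ideal $J_1$ is the Stanley-Reisner ideal of $\Delta$.
\end{proof}

\begin{proof}[ of Theorem~\ref{componentwise theorem}]
Polarization preserves degrees of generators and graded Betti numbers. So it preserves the conditions $\reg I_{\leq j}\leq j$. Suppose for now that $I$ is squarefree. After adjoining a variable, we may assume that some variable divides no generator. Let $\Delta$ be the complex whose facets are the complements of the supports of the minimal generators. By the theorem of Herzog and Hibi (\cite{HH}), $I$ is componentwise linear if and only if $\Delta$ is sequentially Cohen-Macaulay. Proposition~\ref{sequential prop} decides this.

Assume the answer is yes, and put $Q_j=I_{\leq j}/I_{\leq j-1}$. If $Q_j\neq0$, it is generated in degree $j$ and has regularity at most $j$, so its resolution is linear. Its faces are the complements of the faces of $D_{n-j}$. The connecting map
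$$\Tor_{i+1}^S(Q_j,k)\to\Tor_i^S(I_{\leq j-1},k)$$
is zero, because its source lies in degree $i+j+1$ and its target lies in degrees at most $i+j-1$. So the Betti numbers of $I$ are the sums of those of the $Q_j$. Lemma~\ref{dual series lemma} now gives the formula (compare~\cite{HRW})
$$\beta_{i,i+j}(I)=\sum_s\binom{s}{i}h_s(D_{n-j}).$$

A set is a nonface of $\Delta$ exactly when it meets the support of every generator of $I$. So the minimal nonfaces found in Proposition~\ref{sequential prop} give the minimal primes of $I$.

For a general $I$, this gives the minimal primes $P$ of its polarization, in variables $x_{v,l}$. Then
$$I=\bigcap_P\,(x_v^l:\ x_{v,l}\in P),$$
as one checks on monomials. An irreducible monomial ideal that contains an intersection of monomial ideals contains one of them. So the redundant components can be removed by pairwise comparison.
\end{proof}

\section{Simplicial Complexes}\label{complexes section}

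We finish with consequences for complexes given by their facets. In bounded dimension these statements are easy, because all faces can be listed. Here the dimension is arbitrary.

\begin{corollary}
Given the facets of a simplicial complex, one can decide in polynomial time whether it is Cohen-Macaulay, Buchsbaum, a homology sphere, or a closed homology manifold. This holds over any given prime field and over $\ZZ$.
\end{corollary}

\begin{proof}
We may assume the complex is pure and is not a simplex. Over a field, Proposition~\ref{filtration prop} tests the Cohen-Macaulay property. A complex is Cohen-Macaulay over $\ZZ$ exactly when it is so over every field, and Theorem~\ref{characteristic theorem} tests this on the dual ideal.

A complex with facets of size $e$ is a homology sphere exactly when it is Cohen-Macaulay, each ridge lies in two facets, and $h_e=1$ (\cite{Stanley}, Section II.5). A pure complex is Buchsbaum when all its vertex links are Cohen-Macaulay, and it is a closed homology manifold when they are all homology spheres.
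\end{proof}

\begin{corollary}\label{f-vector corollary}
The $f$-vector and the minimal nonfaces of a sequentially Cohen-Macaulay complex can be computed from its facets in polynomial time. In particular this holds for every shellable complex, with no shelling given.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{sequential prop}. By Equation~\ref{face series} and Theorem~\ref{module theorem} $(i)$,
$$\sum_{G\in\Delta}y^{|G|}=\sum_{e,j}h_j(D_e)\,y^j(1+y)^{e-j}.$$
Shellable complexes, pure or not, are sequentially Cohen-Macaulay over every field (\cite{Stanley}, Section III.2).
\end{proof}

When a shelling is supplied, both computations were known to be polynomial, and they are used in reliability theory and in the dualization of Boolean functions (\cite{BP}, \cite{BCEHIK}). Finding a shelling is NP-hard by~\cite{GPPTW}, and Corollary~\ref{f-vector corollary} shows that for these two purposes it is unnecessary. For arbitrary complexes, the algorithm of Fredman and Khachiyan finds the minimal nonfaces in time quasi-polynomial in the input and output (\cite{FK}).

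Kaibel and Pfetsch asked for the complexity of computing the $f$-vector of a polytope from its vertex-facet incidences (\cite{KP}). The boundary of a simplicial polytope is Cohen-Macaulay, and a simple polytope is polar to a simplicial one. So Corollary~\ref{f-vector corollary} solves this problem in polynomial time for simplicial and for simple polytopes. Our method does not settle it for general polytopes.

\end{document}
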